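\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cf}{cf}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\fri}{\mathfrak{i}}
\newcommand{\spec}{\mathfrak{sp}(\mathfrak{i})}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\mathbin{\upharpoonright}}
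\newcommand{\st}{{}^{*}}

\begin{document}

\title[The spectrum of independence and the cofinality of $\fri$]{Prescribing the spectrum of independence, and the consistency of $\fri=\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of independence $\spec$ is the set of cardinalities of maximal independent families on $\omega$, and the independence number $\fri$ is its minimum. Call a set of uncountable cardinals \emph{admissible} if it has a largest element, is closed under singular limits, and contains the successor of each of its members of countable cofinality. Forcing over $L$, without large cardinals and preserving cofinalities, we show that:
\begin{enumerate}
\item Every admissible set can be equal to $\spec$.
\item Every uncountable cardinal can be equal to $\fri$. In particular, $\fri=\aleph_\omega$ is consistent, so $\fri$ can have countable cofinality.
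\end{enumerate}
The main combinatorial tool is a Halpern--L\"auchli theorem for Noetherian spaces.
\end{abstract}

\maketitle

\section{Introduction}

A family $\calA\subseteq[\omega]^\omega$ is \emph{independent} if $\bigcap\calA_0\setminus\bigcup\calA_1$ is infinite whenever $\calA_0,\calA_1\subseteq\calA$ are finite and disjoint. We write $\spec$ for the set of cardinalities of maximal independent families. It consists of uncountable cardinals, its maximum is $\mathfrak c$, and its minimum is $\fri$. This paper concerns two problems. Which sets can be $\spec$? Can $\fri$ have countable cofinality?

For maximal almost disjoint families, the first problem was treated by Hechler~\cite{Hechler}, Blass~\cite{Blass}, and Shelah and Spinas~\cite{ShSp}, and the second was solved by Brendle~\cite{Brendle}. Less has been known for independent families. Fischer and Shelah began the study of $\spec$ in~\cite{FS1}. In~\cite{FS2} they showed that any set of uncountable cardinals can be \emph{contained} in $\spec$, and they obtained equality for some finite and some countably infinite sets. Eskew and Fischer~\cite{EF} studied the spectra of families on uncountable cardinals that are independent for infinite Boolean combinations. Starting from a measurable cardinal, they made the minimum of such a spectrum singular, and they asked which spectra are possible. We return to the classical spectrum and obtain the following (Theorem~\ref{main}).

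\begin{thm*}
Assume $\mathrm{GCH}$ and $\square_\kappa$ for all singular $\kappa$ of countable cofinality. Let $C$ be a set of uncountable cardinals which is \emph{admissible}, that is:
\begin{enumerate}
\item $C$ has a largest element;
\item every singular limit point of $C$ belongs to $C$;
\item if $\theta\in C$ and $\cf(\theta)=\omega$, then $\theta^+\in C$.
\end{enumerate}
Then there is a proper $\aleph_2$-c.c.\ poset forcing $\spec=C$.
\end{thm*}

The hypotheses hold in $L$. Nothing is required of the size of $C$ or of its minimum, and $C=\{\aleph_\omega,\aleph_{\omega+1}\}$ settles the second problem.

\begin{cor*}
If $\mathrm{ZFC}$ is consistent, then so is $\mathrm{ZFC}+\fri=\aleph_\omega$.
\end{cor*}

Condition (1) is necessary. We do not know whether (2) and (3) are, so the theorem stops short of a characterization. These conditions concern only singular cardinals and successors of singular cardinals of countable cofinality. At all other uncountable cardinals below $\mathfrak c$, membership in $\spec$ can be prescribed freely.

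The plan of the proof is to add, for each $\theta\in C$, an $\aleph_1$-generated filter and $\theta$ many sets that are independent and maximal modulo the filter. The filter is then absorbed into the family by a device of Kunen~\cite{Kunen}, in the form used in~\cite{EF}. The forcing has to resemble a product closely enough to exclude all other sizes. It cannot be a countable support product (Remark~\ref{product}), so we let the coordinates depend on one another, and we control the dependence by a family of closed sets of coordinates.

In Section~\ref{section.spaces} we define these closed sets and prove a dense-set Halpern--L\"auchli theorem~\cite{HL} adapted to them. Section~\ref{section.rich} contains the finite combinatorics of the coordinates that add splitting reals. They are responsible for $\fri\geq\min C$, and they combine splitting trees~\cite{Spinas} with the bigness arguments of creature forcing~\cite{RS}. In Section~\ref{section.forcing} we define the forcing and show that it preserves cofinalities. Its conditions are systems of Boolean equations, as in Shelah's model of $\fri<\mathfrak u$~\cite{Shelah}, and fusion follows the pattern of the generalized Sacks iterations in~\cite{GJ,Kanovei}. Section~\ref{section.max} proves $C\subseteq\spec$, and Section~\ref{section.restrictions} proves the reverse inclusion. Section~\ref{section.questions} lists open questions.

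\section{Noetherian spaces}\label{section.spaces}

\begin{defi}
A \emph{space} is a set $S$ with a family of \emph{closed} subsets which contains $S$ and all finite sets and is closed under finite unions and intersections. A subset of a space is a space, with the traces of closed sets as its closed sets. We call $S$ \emph{Noetherian} if it is countable, has only countably many closed sets, and has no infinite strictly decreasing sequence of closed sets.
\end{defi}

Suppose $A$ is Noetherian, $S$ is countable and $f:S\to A$. The sets $f^{-1}[E]\cup u$, with $E$ closed and $u$ finite, make $S$ a Noetherian space, which we call the \emph{pullback} of $A$.

\subsection{The space of coordinates}

A \emph{cofinal Kurepa family} on a set $\Lambda$ is a cofinal $\calK\subseteq[\Lambda]^{\leq\omega}$ such that $\{A\cap Z:Z\in\calK\}$ is countable for every countable $A$. If GCH holds and $\square_\kappa$ holds for all singular $\kappa$ of countable cofinality, then every set carries such a family; see \cite[Section 7.6]{Todorcevic} and \cite[Section 2]{Brian}. This is our only use of squares.

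For the rest of the paper we assume GCH, we fix an admissible set $C$, and we assume that $\lambda=\max C$ carries a cofinal Kurepa family. By admissibility $\cf(\lambda)>\omega$, so $\lambda^{\aleph_0}=\lambda$.

Let $I=C\times\omega_1$, and put $\theta_i=\theta$ for $i=(\theta,\gamma)\in I$. Take one more index $\star$, with $\theta_\star=\min C$. Let $\calT$ be the set of Noetherian spaces with underlying set $\omega$, so $|\calT|\leq\aleph_1$. Put
\[
\Lambda_i=\{i\}\times\theta_i\times\calT\times\omega,\qquad \Lambda=\bigcup\{\Lambda_i:i\in I\cup\{\star\}\}.
\]
The members of $\Lambda_i$ are the \emph{coordinates} with \emph{label} $i$. We have $|\Lambda_i|=\theta_i$ and $|\Lambda|=\lambda$.

Fix a cofinal Kurepa family $\calK$ on $\Lambda$. As in~\cite{GP}, choose representatives modulo finite sets, and let $\hat Z$ be the representative of a countable $Z\subseteq\Lambda$. Choose $K(Z)\in\calK$ containing $Z\cup\hat Z$. We make $\Lambda$ a space by taking as closed sets the finite unions of finite intersections of sets of the following three kinds:
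\begin{enumerate}[(i)]
\item finite sets;
\item sets $N$ such that $K(Z)\subseteq N$ for all countable $Z\subseteq N$;
\item the sets $E(\zeta,\tau,F)=\{(i,\zeta,\tau,n)\in\Lambda:i\in I\cup\{\star\},\ n\in F\}$, where $\zeta<\lambda$, $\tau\in\calT$, and $F$ is closed in $\tau$.
\end{enumerate}

\begin{lem}\label{space}
Every countable $A\subseteq\Lambda$ is Noetherian and is contained in a closed set of size at most $\aleph_1$.
\end{lem}

\begin{proof}
For the second assertion, close $A$ under $K$ in $\omega_1$ steps, using CH.

Each of the three kinds is closed under finite intersections. The traces on $A$ of each kind form a countable family with the descending chain condition. This is clear for (i) and (iii). If $N$ is as in (ii), then $N\cap A=K(N\cap A)\cap A$, so there are only countably many such traces. Suppose that $N_k\cap A$, $k<\omega$, were strictly decreasing. Pick $\xi_k\in A\cap N_k\setminus N_{k+1}$ and let $Z=\{\xi_k:k<\omega\}$. Every $N_k$ contains a cofinite part of $Z$, and hence contains $\hat Z$. This is absurd, as $\hat Z$ contains some $\xi_k$.

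It follows that the family $\calB$ of finite intersections of these traces is countable and has the descending chain condition. By induction on $B\in\calB$, the closed subsets of $B$ have the descending chain condition. Indeed, a proper closed subset of $B$ is a finite union of smaller members of $\calB$, and the condition passes to finite unions. Now take $B=A$.
\end{proof}

\subsection{A Halpern--L\"auchli theorem}

Let $\st V$ be the ultrapower of $V$ by a nonprincipal ultrafilter on $\omega$. We use the usual language of standard, internal and hyperfinite objects. Besides transfer we need only \emph{saturation}: countably many internal requirements can be met simultaneously if any finitely many can. For hyperfinite $u$, the set $2^u$ consists of the internal functions.

A \emph{$\Pi$-order} is a nonempty set $\bbQ=\bigcap_{m<\omega}\bbQ_m$, where the $\bbQ_m$ are internal and decreasing and $\bbQ_0$ carries an internal preorder. By saturation, countable decreasing sequences in $\bbQ$ have lower bounds.

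\begin{defi}
Let $S$ be Noetherian. A \emph{hull} of $S$ is a hyperfinite set $u$ with $S\subseteq u\subseteq\st S$. A \emph{grid} on $u$ is an internal map $\sigma:2^{u'}\to2^u$, where $u'\subseteq u$ is also a hull, such that:
\begin{enumerate}
\item $\sigma(x)\supseteq x$ for all $x$;
\item for every closed $F\subseteq S$, $\sigma(x)\res\st F$ depends only on $x\res\st F$.
\end{enumerate}
For a finite partial function $s:S\to2$, let $\sigma[s]=\{y\in\ran\sigma:s\subseteq y\}$.
\end{defi}

Compositions of grids are grids. Ordered by inclusion of ranges, the grids on $u$ form a $\Pi$-order.

\begin{thm}\label{HL}
Let $S$ be Noetherian, $u$ a hull of $S$, and $\bbQ$ a $\Pi$-order. For $k<\omega$ let $q\mapsto Z_k(q)\subseteq2^u$ be an internal map with $Z_k(q)\subseteq Z_k(q')$ whenever $q'\leq q$ in $\bbQ$. Suppose that for all $x\in2^u$ and $q\in\bbQ$ there are $q'\leq q$ in $\bbQ$ and $k$ with $x\in Z_k(q')$.

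Then for every $q\in\bbQ$ there are $q'\leq q$ in $\bbQ$, $k<\omega$, a finite $s$, and a grid $\sigma$ on $u$ such that $\sigma[s]\subseteq Z_k(q')$.
\end{thm}

\begin{proof}
We prove the statement for all subspaces of a closed set, by induction on that closed set. Thus we may assume it for every subspace of a proper closed subset of $S$. If $S$ is finite, take $s$ to be total.

\smallskip\noindent
\emph{Case 1: $S$ is the union of two proper closed sets.} Let $S_1$ be one of them, let $S_2=S\setminus S_1$, and let $u_l=u\cap\st S_l$. Let $\bbQ'$ be the product of $\bbQ$ with the $\Pi$-order of grids on $u_2$. For $k<\omega$ and finite partial $s:S_2\to2$ put
\[
Z_{k,s}(q,\rho)=\{x\in2^{u_1}:x\cup y\in Z_k(q)\text{ for all }y\in\rho[s]\}.
\]
Given $x\in 2^{u_1}$ and $(q,\rho)\in\bbQ'$, apply the theorem for $S_2$ to the sets $\{y:x\cup\rho(y)\in Z_k(\cdot)\}$, and compose the resulting grid with $\rho$. This gives $(q',\rho')\leq(q,\rho)$ with $x\in Z_{k,s}(q',\rho')$ for some $k,s$. So the theorem for $S_1$ applies to $\bbQ'$ and the sets $Z_{k,s}$. It yields $\sigma_1[s_1]\subseteq Z_{k,s}(q',\rho)$. The grid $\sigma_1\times\rho$ and the function $s_1\cup s$ are as required.

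\smallskip\noindent
\emph{Case 2: $S$ is infinite, and Case 1 fails.} Then finitely many proper closed sets are always contained in a single one. Suppose that the conclusion fails for $q_0$. We claim:
\begin{itemize}
\item[$(*)$] For all $k$, $q\leq q_0$, $\sigma$ and $s$, there are $q'\leq q$, $\sigma'\leq\sigma$ and $s'\supseteq s$ such that $\sigma'[s']\cap Z_k(q'')=\emptyset$ for all $q''\leq q'$ in $\bbQ$.
\end{itemize}
This suffices. Apply $(*)$ successively for $k=0,1,\dots$, take a lower bound $q$ of the resulting members of $\bbQ$, and take a point $x$ common to the resulting decreasing sequence of nonempty internal sets $\sigma'[s']$. Then $x$ and $q$ violate the hypothesis.

Suppose $(*)$ fails for $k,q,\sigma,s$. Pulling back along $\sigma$, we may assume that $\sigma$ is the identity. Let $F$ be a proper closed set, let $v\subseteq F$ be finite with $\dom s\subseteq v$, and let $w=(u\cap\st F)\setminus v$. For $t\in2^v$ and $r\in\bbQ_0$ put
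\begin{align*}
Z^t_\infty(r)&=\{x\in2^w:t\cup x\text{ has an extension in }Z_k(r)\},\\
Z^t_m(r)&=\{x\in2^w:x\notin Z^t_\infty(r')\text{ for all }r'\leq r\text{ in }\bbQ_m\}\qquad(m<\omega).
\end{align*}
If $r\in\bbQ$ and $x\notin Z^t_\infty(r')$ for all $r'\leq r$ in $\bbQ$, then by saturation $x\in Z^t_m(r)$ for some $m$. So for each $t$ these sets satisfy the hypothesis of the theorem.

Go through the finitely many $t\in2^v$ that extend $s$, while strengthening $q'\leq q$, a grid $\rho$ on $w$, and a finite partial function $s':F\setminus v\to2$. At the step for $t$, apply the theorem for the space $F\setminus(v\cup\dom s')$ to the preimages of the above sets under $y\mapsto\rho(s'\cup y)$. After strengthening, $\rho[s']$ is contained in $Z^t_\infty(q')$ or in some $Z^t_m(q')$. In the latter case $q'$, the grid $\rho\times\mathrm{id}$ on $u$, and $t\cup s'$ would witness $(*)$. So the former case occurs at every step.

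At the end fix $x\in\rho[s']$. For each $t\in2^v$ choose $y_t\in2^u$ extending $t\cup x$, with $y_t\in Z_k(q')$ if $t\supseteq s$. The map $t\mapsto y_t$ satisfies clause (1) of the definition of a grid, and it satisfies clause (2) for $S$ and for all closed subsets of $F$. Since $F$ and $v$ were arbitrary, saturation gives a grid $\sigma'$ and $q'\leq q$ in $\bbQ$ with $\sigma'[s]\subseteq Z_k(q')$. This contradicts the choice of $q_0$.
\end{proof}

\section{Rich sets}\label{section.rich}

By the product Ramsey theorem, fix an increasing $R:\omega\to\omega$ with $R(0)=2$ and the following property for $k\geq1$. Every coloring of a product of at most $k$ sets of size $R(k)$ with $2^{R(k-1)^k}$ colors is constant on a product of subsets of size $R(k-1)$.

\begin{defi}
Let $\alpha\geq1$ be rational, $\eps\in2$, and $J\subseteq\omega$.
\begin{enumerate}
\item An \emph{$\alpha$-cube} is a product $H=H_1\times\dots\times H_T$, where $T\geq0$ and $|H_d|=R(\lfloor\alpha d\rfloor)$.
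\item A map $w:H\to2^\omega$ is \emph{$\eps$-good on $J$} if, for each $m\in J$, every product of two-element subsets of the factors contains a point $y$ with $w(y)(m)=\eps$.
\item A set $W\subseteq2^\omega$ is \emph{$(\eps,\alpha)$-rich on $J$} if for every finite $J_0\subseteq J$, some map from an $\alpha$-cube into $W$ is $\eps$-good on $J_0$.
\end{enumerate}
\end{defi}

Goodness survives shrinking the factors and adding dummy factors. In particular, richness for $\alpha$ implies richness for smaller values. Richness on a finite $J_0$ depends only on $\{a\res J_0:a\in W\}$, so richness passes to intersections of decreasing sequences of compact sets.

\begin{lem}\label{rich}\hfill
\begin{enumerate}
\item\label{ramsey} Let $\beta\geq2$ be an integer. Every $2$-coloring of a product of at most $\beta$ many $\beta$-cubes, each with $T$ factors, is constant on a product of $(\beta-1)$-subcubes.
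\item\label{concat} Let $w:H\to2^\omega$ be $\eps$-good on $J$, where $H$ is an $\alpha$-cube with $T$ factors. Suppose that $\{a\in W:a\res J=w(y)\res J\}$ is $(\eps,\alpha(T+1))$-rich on $J'$ for every $y\in H$. Then $W$ is $(\eps,\alpha)$-rich on $J\cup J'$.
\item\label{stagger} For $\alpha<\alpha^+$ there is $r<\omega$ with the following property. If the sets $B_j$, $j<r$, are pairwise disjoint and $W_j$ is $(\eps,\alpha^+)$-rich on $J\setminus B_j$, then $\bigcup_{j<r}W_j$ is $(\eps,\alpha)$-rich on $J$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $d=T,\dots,1$ in turn, we make the color independent of the $d$-th factors. Let $k=\beta d$. The $d$-th factors have size $R(k)$, and there are fewer than $k$ earlier factors, each of size at most $R(k-1)$. Color a point of the product of the $d$-th factors by the coloring it induces on the earlier factors. We get homogeneous subsets of size $R(k-1)\geq R((\beta-1)d)$.

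(2) Given a finite part of $J'$, choose witnesses $w_y$ for the sets in the hypothesis, all defined on one cube $H'$. Since $\alpha(T+1)d\geq\alpha(T+d)$, we can shrink $H'$ so that $H\times H'$ is an $\alpha$-cube. Use the map $(y,y')\mapsto w_y(y')$.

(3) Choose $d_0$ with $\alpha(d+1)\leq\alpha^+d$ for all $d\geq d_0$, and let $r=R(\lfloor\alpha d_0\rfloor)$. Given a finite $J_0\subseteq J$, take maps $w_j$ into $W_j$ that are good on $J_0\setminus B_j$, all defined on one $\alpha^+$-cube with at least $d_0$ factors. Insert the index $j$ as a new $d_0$-th factor, and shrink the other factors to get an $\alpha$-cube. The map $(j,y)\mapsto w_j(y)$ is good on $J_0$, because each $m$ lies in at most one $B_j$.
\end{proof}

\section{The forcing}\label{section.forcing}

The members of $\Lambda\times\omega_1$ are called \emph{bits}, and the bit $(\xi,\gamma)$ lies \emph{over} $\xi$. For $z\in2^{\Lambda\times\omega_1}$, define $a_\xi(z)\in2^\omega$ by $a_\xi(z)(n)=z(\xi,n)$. We identify subsets of $\omega$ with their characteristic functions. The bits $(\xi,\gamma)$ with $\gamma\geq\omega$ serve as auxiliary variables. A \emph{new} bit is an auxiliary bit that occurs in none of the countably many objects under discussion.

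A \emph{system} $p$ declares countably many bits \emph{bound} and all others \emph{free}. For each bound bit it has an equation, expressing that bit as a Boolean function of finitely many free bits. We regard a variable as occurring in an equation only if the function depends on it. Let $[p]\subseteq2^{\Lambda\times\omega_1}$ be the set of solutions. A bit is \emph{used} if it occurs on either side of an equation, and the \emph{support} of $p$ is the set of coordinates of used bits. A \emph{stem} is a finite partial assignment $s$ of free bits. Binding these bits to the given constants yields a system $p_s$. Put
\[
W^p_\xi(s)=\{a_\xi(z):s\subseteq z\in[p]\}.
\]

\begin{defi}
A condition $p\in\bbP$ is a system together with infinite sets $Y^p_i\subseteq\omega$ for $i\in I$, all but countably many equal to $\omega$, such that:
\begin{itemize}
\item[(L)] For every closed $E\subseteq\Lambda$, only finitely many bits not over $E$ occur in the equations for the bits over $E$.
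\item[(F)] For $i\in I$ and $\xi\in\Lambda_i$, the bit $(\xi,n)$ is free for all but finitely many $n\in Y^p_i$.
\item[(R)] For $\xi\in\Lambda_\star$, every stem $s$, and all $\eps,\alpha$, the set $W^p_\xi(s)$ is $(\eps,\alpha)$-rich on $[m,\infty)$ for some $m$.
\end{itemize}
Let $q\leq p$ if $[q]\subseteq[p]$, every bit bound in $p$ is bound in $q$, and $Y^q_i\subseteq^*Y^p_i$ for all $i$.
\end{defi}

To verify (R), it suffices to verify it for some extension of each stem. Hence binding finitely many free bits to functions of finitely many other free bits always gives a stronger condition. In particular $p_s\leq p$. A generic filter $G$ determines a unique point $z_G\in\bigcap_{p\in G}[p]$, and we write $a_\xi$ for $a_\xi(z_G)$.

\begin{remark}\label{product}
Dependence between coordinates is essential. Already the full product of countably many copies of Sacks forcing destroys every maximal independent family $\calA$ of the ground model. To see this, take distinct $A_{j,k}\in\calA$, and let $\Delta_j(n)$ be the least $k$ with $n\in A_{j,k}$, or $0$ if there is none. Let $X(n)=\sum_{j\leq n}g_j(\Delta_j(n))\bmod 2$, where the $g_j$ are the generic reals. Given a condition and a Boolean combination $B$ from $\calA$, choose $j$ such that no $A_{j,k}$ occurs in $B$, and then choose $k$ such that $g_j(k)$ is undecided. For each of the infinitely many $n\geq j$ in $B$ with $\Delta_j(n)=k$, either value of $X(n)$ can be forced. So $X$ splits $B$.
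\end{remark}

\subsection{Promises and fusion}

\begin{defi}
There are three kinds of \emph{promises}.
\begin{enumerate}
\item A \emph{freeness promise} is a bit. A condition $p$ \emph{keeps} it if the bit is free.
\item A \emph{locality promise} is a pair $(E,u)$, where $E$ is closed and $u$ is a finite set of bits. It is kept if the bits in $u$ are free and the equations for bits over $E$ involve only bits over $E$ or in $u$.
\item A \emph{richness promise} is a tuple $(\xi,s,\eps,\alpha,m)$ with $\xi\in\Lambda_\star$. It is kept if $s$ is a stem and $W^p_\xi(s)$ is $(\eps,\alpha^+)$-rich on $[m,\infty)$ for some $\alpha^+>\alpha$.
\end{enumerate}
\end{defi}

Given $p$ and finitely many closed sets $E$, by (L) some $p_s$ keeps all the promises $(E,\emptyset)$. The next lemma strengthens one part of a condition while keeping locality promises.

\begin{lem}\label{graft}
Let $u$ be a finite set of free bits of $p$, let $t\in2^u$, and let $r\leq p_t$. Let $\calL$ be a finite set of locality promises kept by $p$, such that $r$ keeps $(E,u_E\setminus u)$ for every $(E,u_E)\in\calL$. Then there is $q\leq p$ which keeps $\calL$, leaves $u$ free, and satisfies $q_t=r$.

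Suppose moreover that $(\{\xi\},u_\xi)\in\calL$ with $u_\xi\cap u=\emptyset$, and that $j\not\subseteq t$ is an assignment of the bits of $u$ over $\xi$. Then $W^q_\xi(s\cup j)=W^p_\xi(s\cup j)$ for every stem $s$ of $r$ that avoids the new bits introduced in the construction.
\end{lem}

\begin{proof}
For a coordinate $\xi$, let $S(\xi)$ be the set of bits that belong to $(E\times\omega_1)\cup u_E$ for every $(E,u_E)\in\calL$ with $\xi\in E$. Consider a bit $b\notin u$ over $\xi$ which is free in $p$ and has an equation $b=f_b$ in $r$. Choose a new bit $b'$ over $\xi$, and impose
\[
z(b)=\begin{cases}f_b(z)&\text{if $z$ agrees with $t$ on }u\cap S(\xi),\\ z(b')&\text{otherwise.}\end{cases}
\]
Substitute these equations into those of $p$, and put $Y^q_i=Y^r_i$. The free bits of $q$ are those of $r$ together with $u$, and $q_t=r$. Inspection of the equations shows that $q$ keeps $\calL$ and satisfies (L) and (F).

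For (R), fix $\xi$ and a stem $s\cup t'$ of $q$, where $t'\in2^u$ and $\dom s\cap u=\emptyset$. In $p$, the real $a_\xi$ depends only on free bits in $S(\xi)$. Suppose first that $t'$ agrees with $t$ on $u\cap S(\xi)$. If $b\in S(\xi)$ received a new equation, then $b$ lies in no $u_E$. So its coordinate $\eta$ lies in every $E$ from $\calL$ that contains $\xi$, and $S(\eta)\subseteq S(\xi)$. Thus the first case of the equation applies to all such $b$, and $W^q_\xi(s\cup t')=W^r_\xi(s)$.

Otherwise the second case applies to all the new equations over $\xi$, and these merely rename variables. Extend $s$ so as to decide the finitely many $p$-free bits not over $\xi$ on which $a_\xi$ depends. Then $W^q_\xi(s\cup t')=W^p_\xi(s')$ for some stem $s'$ of $p$. This proves (R). The last assertion follows from the same renaming, since the bits in $u_\xi$ remain free.
\end{proof}

For countable $A\subseteq\Lambda$, let $\bbP_A$ be the set of conditions with support contained in $A$. Fix an enumeration of $A$ of type at most $\omega$. A \emph{pair} $(p,\Pi)$ consists of $p\in\bbP_A$ and a finite set $\Pi$ of promises, about bits over $A$, that $p$ keeps. A pair $(q,\Pi')$ is \emph{stronger} if $q\leq p$ and $\Pi'\supseteq\Pi$. In the \emph{fusion game} on $A$, two players alternately strengthen a pair for $\omega$ rounds, and Player II may only add promises. Let $p_k$ be the condition of round $k$. A bit is \emph{relevant} if it is in $A\times\omega$ or has appeared in a move of Player I.

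\begin{lem}\label{fusion}
Player II has a strategy, mentioning only relevant bits, which ensures that some $q\in\bbP_A$ lies below all $p_k$ and keeps all the promises made.
\end{lem}

\begin{proof}
By bookkeeping, Player II performs the following countably many tasks.
\begin{enumerate}[(a)]
\item For each relevant bit, promise the freeness of the free bits on which it currently depends (of the bit itself, if it is free).
\item For each of the countably many traces on $A$ of closed sets, make a locality promise for a closed set with that trace.
\item For $\xi\in A\cap\Lambda_\star$, $\eps\in2$, an integer $\alpha$, and a finite assignment $s$ of relevant bits, make a promise $(\xi,s,\eps,\alpha,m)$ if $s$ is still a stem.
\item For each richness promise made, make the same promise with a larger $\alpha$.
\item Suppose that $i\in I$, and that $A$ meets $\Lambda_i$ or some $Y^{p_k}_i\neq\omega$. In infinitely many rounds $k$, choose $n\geq k$ in $\bigcap_{l\leq k}Y^{p_l}_i$ such that $(\xi,n)$ is free for the first $k$ members $\xi$ of $A\cap\Lambda_i$, and promise that these bits stay free.
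\end{enumerate}
Let $Y^q_i$ consist of the numbers chosen in (e), and let $Y^q_i=\omega$ for the other $i$. A bit is bound in $q$ if it is bound in some $p_k$. By (a) its equation is eventually constant and involves only bits that are never bound. These equations form the system $q$, and $[q]=\bigcap_k[p_k]$ by compactness. Hence $W^q_\xi(s)=\bigcap_kW^{p_k}_\xi(s)$ for every stem $s$ of $q$. With (d), this shows that $q$ keeps all promises. Now (L), (R) and (F) follow from (b), (c) and (e), respectively.
\end{proof}

Strengthening a condition may destroy richness on a finite interval. We get around this by making many copies of each coordinate in $\Lambda_\star$ and strengthening different copies on disjoint intervals.

Call a set $\Pi$ of promises \emph{complete} if it contains the freeness promise for every bit it mentions, and a locality promise $(\{\xi\},u_\xi)$ for every $\xi$ that has a richness promise in $\Pi$. Suppose that $p$ keeps a complete set $\Pi$, and fix a witness $\alpha^+$ for each richness promise. Let $v$ be a finite set of new bits, and let $v_\xi$ be its part over $\xi$.

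\begin{defi}
A condition $q\leq p$ \emph{keeps $\Pi$ in shifts} if it keeps the freeness and locality promises, leaves $v$ free, and there are finite sets $B_{\xi,j}\subseteq\omega$, for $j\in2^{v_\xi}$, such that:
\begin{enumerate}
\item for each $\xi$, the sets $B_{\xi,j}$ are pairwise disjoint;
\item for each $(\xi,s,\eps,\alpha,m)\in\Pi$ and each $j$, the set $W^q_\xi(s\cup j)$ is $(\eps,\alpha^+)$-rich on $[m,\infty)\setminus B_{\xi,j}$.
\end{enumerate}
\end{defi}

The condition $p$ itself keeps $\Pi$ in shifts, with all $B_{\xi,j}$ empty. For $t\in2^v$ we write $B_{\xi,t}$ for $B_{\xi,t\res v_\xi}$. By the promise $(\{\xi\},u_\xi)$, we have $W^{q_t}_\xi(s)=W^q_\xi(s\cup t\res v_\xi)$.

\begin{lem}\label{shift}
Let $\Pi$ be finite, let $q$ keep $\Pi$ in shifts, let $t\in2^v$, and let $B$ be a finite set disjoint from all $B_{\xi,j}$. Suppose that $r\leq q_t$ keeps the freeness and locality promises, and that $W^r_\xi(s)$ is $(\eps,\alpha^+)$-rich on $[m,\infty)\setminus(B_{\xi,t}\cup B)$ for each richness promise. Then some $q'\leq q$ with $q'_t=r$ keeps $\Pi$ in shifts, with $B$ added to each $B_{\xi,t}$ and the other sets unchanged.
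\end{lem}

\begin{proof}
Apply Lemma~\ref{graft} with $u=v$. If $j\subseteq t$, then $W^{q'}_\xi(s\cup j)\supseteq W^r_\xi(s)$. Otherwise $W^{q'}_\xi(s\cup j)=W^q_\xi(s\cup j)$.
\end{proof}

\subsection{Preservation of cofinalities}

By a \emph{model} we mean an elementary submodel of a large rank-initial segment of $V$ that contains all the objects fixed so far. An open set $\calD\subseteq\bbP$ \emph{covers} $q$ if there is a finite set $u$ of free bits with $q_x\in\calD$ for all $x\in2^u$. In that case $\calD$ covers all extensions of $q$.

\begin{lem}\label{dense}
If $p$ keeps a finite set $\Pi$ of promises and $\calD$ is dense and open, then some $q\leq p$ keeps $\Pi$ and is covered by $\calD$. If a countable model $M$ contains $p$, $\calD$ and the bits mentioned in $\Pi$, then $q$ can be found in $M$.
\end{lem}

\begin{proof}
We may assume that $\Pi$ is complete. Choose $v$ with each $2^{|v_\xi|}$ large enough for Lemma~\ref{rich}(\ref{stagger}), applied to $(\alpha+\alpha^+)/2$ and $\alpha^+$ for each richness promise about $\xi$. Then a condition that keeps $\Pi$ in shifts keeps $\Pi$. So it suffices to show that if $q$ keeps $\Pi$ in shifts and $t\in2^v$, then some $q'\leq q$ keeps $\Pi$ in shifts and has $q'_t$ covered by $\calD$.

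Choose $l$ above all $B_{\xi,j}$ and all thresholds $m$ in $\Pi$. Let $u$ be a finite set of free bits of $q_t$ which contains the bits mentioned in $\Pi$ and determines $a_\xi\res l$ for every $\xi$ with a richness promise. Start with $r=q_t$ and go through all $x\in2^u$. At each step, extend $r_x$ to a member of $\calD$ that keeps $(E,\emptyset)$ for all closed sets $E$ in $\Pi$, and strengthen $r$ by Lemma~\ref{graft}. The final $r$ is covered by $\calD$, leaves $u$ free, and keeps the locality promises.

For each richness promise, choose a map from an $\alpha^+$-cube into $W^{q_t}_\xi(s)$ which is $\eps$-good on $[m,l)\setminus B_{\xi,t}$. The restriction to $l$ of each of its values is determined by some $x\in2^u$ extending $s$. By (R) and Lemma~\ref{rich}(\ref{concat}), for all large $l'$ the hypothesis of Lemma~\ref{shift} holds with $B=[l,l')$. That lemma gives $q'$.

The closed sets in $\Pi$ need not belong to $M$. However, each of the finitely many steps uses only their traces on a countable set in $M$, and these traces are in $M$ by Lemma~\ref{space}. So every step can be carried out in $M$.
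\end{proof}

A condition $p$ \emph{reads} a name $\dot X$ for a subset of $\omega$ if for each $n$ it is covered by the set of conditions deciding $\dot X(n)$. Then $p$ forces $\dot X=X(z_G)$, where each $X(z)(n)$ is a Boolean function of finitely many free bits of $p$. A \emph{support of the reading} is a countable set containing the support of $p$ and the coordinates of these bits.

If $M$ is a countably closed model, then $M\cap\Lambda$ is closed. Suppose $p$ keeps $(M\cap\Lambda,\emptyset)$. Let $p\res M$ consist of the equations for bits over $M$ and the sets $Y^p_i$ for $i\in M$, with $\omega$ at the other $i$. This is a condition in $M$, and $p\leq p\res M$. If $p\leq p_0\in M$, then $p\res M\leq p_0$.

\begin{thm}\label{preserve}
The poset $\bbP$ is proper and $\aleph_2$-c.c., and every name for a subset of $\omega$ is read by a dense set of conditions. Hence $\bbP$ preserves cofinalities and forces $\mathfrak c\leq\lambda$.
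\end{thm}

\begin{proof}
Let $M$ be a countable model and $p\in M$. Play the fusion game on $M\cap\Lambda$ from $p$, against the strategy of Lemma~\ref{fusion}. By Lemma~\ref{dense}, Player I can play conditions in $M$ so that every dense open set in $M$ covers one of them. The outcome is $M$-generic and reads all names in $M$.

Next let $\calA$ be a maximal antichain, and let $M$ be a countably closed model of size $\aleph_1$ with $\calA\in M$. Any condition has an extension $p$ that keeps $(M\cap\Lambda,\emptyset)$. Take $r\in M$ below $p\res M$ and below a member of $\calA\cap M$. Add to $r$ the sets $Y^p_i$ for $i\notin M$ and the equations of $p$ for bits not over $M$, substituting for the variables bound in $r$. Clauses (L) and (F) are inherited, and so is (R) for $\xi\in M$. For $\xi\notin M$, clause (R) follows by deciding the finitely many bits not over $\xi$ on which $a_\xi$ depends in $p$. So $p$ and $r$ are compatible. It follows that $\calA\subseteq M$.

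Finally, every real of the extension is $X(z_G)$ for one of $\lambda^{\aleph_0}=\lambda$ functions $X$.
\end{proof}

\section{Maximality}\label{section.max}

Fix $i\in I$ and put $\Gamma=\Lambda_i\cup\Lambda_\star$, so $|\Gamma|=\theta_i$. For a finite partial function $e:\Gamma\to2$, let
\[
a^e(z)=\{n:z(\xi,n)=e(\xi)\text{ for all }\xi\in\dom e\},
\]
and let $a^e=a^e(z_G)$. Let $\calU_i$ be the filter generated by the cofinite sets and the sets $Y^p_i$ for $p\in G$. It has a base of ground model sets, hence of size at most $\aleph_1$.

\begin{thm}\label{canon}
The following hold in $V[G]$.
\begin{enumerate}
\item The set $Y\cap a^e$ is infinite for all $Y\in\calU_i$ and all $e$.
\item Every $X\in2^\omega$ is constant on some such set $Y\cap a^e$.
\end{enumerate}
\end{thm}

For (2), suppose that $p^0$ reads $\dot X$ by the function $X$, with support $A$. A \emph{target} is a triple $(c,s,e)$, where $c\in2$, $s$ is a finite assignment of bits, and $e:A\cap\Gamma\to2$ is a finite partial function. A condition $q$ \emph{hits the target at $n$} if $X(z)(n)=c$ whenever $s\subseteq z\in[q]$ and $n\in a^e(z)$. The main step is to find one target that can be hit while keeping any finite number of promises.

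\begin{lem}\label{key}
Let $p\leq p^0$ be in $\bbP_A$, and let it keep a countable set $\Pi$ of promises about bits over $A$. Let $F$ be the set of free bits of $p$ that are used by $p$, lie in $A\times\omega$, or are mentioned in $\Pi$. There is a target $(c,s,e)$ with $\dom s\subseteq F$ such that the following holds for all finite $\Pi_0\subseteq\Pi$ and all $k$.
\begin{itemize}
\item[$(\dagger)$] There are $n\in Y^p_i\setminus k$ and $q\leq p$ in $\bbP_A$ such that $q$ keeps $\Pi_0$, leaves $(\xi,n)$ free for the first $k$ members $\xi$ of $A\cap\Lambda_i$, and hits the target at $n$.
\end{itemize}
\end{lem}

\begin{proof}
We apply Theorem~\ref{HL} twice. The inner application hits some target, at the cost of richness on two intervals. The outer one makes the target the same for many shifts.

Enlarge $\Pi$, without changing $F$, so that it is complete and contains:
\begin{itemize}
\item the freeness promise for every bit in $F$;
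\item a locality promise for every trace on $A$ of a closed set;
\item a promise $(\xi,s,\eps,\alpha,m)$ for all $\xi\in A\cap\Lambda_\star$, all stems $s$ on $F$, all $\eps$, and all integers $\alpha$.
\end{itemize}
Fix the witnesses $\alpha^+$. Let $S_1$ consist of $\aleph_0$ new bits over each $\xi\in A\cap\Lambda_\star$. Regard $S_1$ as a pullback of $A$, and let $v$ be a hull of it. Fix an infinite $n\in\st Y^p_i$.

Let $\bbQ$ consist of the $q\leq\st p$ in $\st\bbP_A$, together with internal families $\langle B_{\xi,j}\rangle$ of hyperfinite sets, such that:
\begin{itemize}
\item $q$ keeps the standard promises of $\Pi$ in shifts, as witnessed by $v$ and $\langle B_{\xi,j}\rangle$;
\item $(\xi,n)$ is free in $q$ for every $\xi\in A\cap\Lambda_i$;
\item no $B_{\xi,j}$ contains $n$ or a standard integer.
\end{itemize}
Here $\xi$ in $B_{\xi,j}$ ranges over the coordinates of $v$. Preorder $\bbQ$ by the conditions $q$. By (F), $\st p$ with empty sets $B_{\xi,j}$ belongs to $\bbQ$, so $\bbQ$ is a $\Pi$-order.

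\begin{claim}\label{inner}
For all $q\in\bbQ$ and $t\in2^v$ there are $q'\leq q$ in $\bbQ$ and a standard target $(c,s,e)$, with $\dom s\subseteq F$, which $q'_t$ hits at $n$.
\end{claim}

\begin{proof}
Choose infinite integers $l'<n<h$ such that every $B_{\xi,j}$ is contained in $[l',h)$. Put $J_\xi=[l',h)\setminus B_{\xi,t}$, so that $n\in J_\xi$. By saturation there are an infinite integer $\beta$, a hull $u$ of $F$, and hulls $A_i$ of $A\cap\Lambda_i$ and $A_\star$ of $A\cap\Lambda_\star$, such that:
\begin{enumerate}[(i)]
\item the bits in $u$ are free in $q_t$, and none has the form $(\xi,n)$;
\item for $\xi\in A_i$, the bit $(\xi,n)$ is free in $q_t$;
\item for $\xi\in A_\star$ we have $v_\xi\neq\emptyset$, the real $a_\xi$ depends in $q_t$ only on bits over $\xi$ or in $u$, and $W^{q_t}_\xi(x)$ is $(\eps,\beta+1)$-rich on $J_\xi$ for all $x\in2^u$ and $\eps\in2$.
\end{enumerate}
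Let $u^+\supseteq u$ be a hyperfinite set of free bits of $q_t$ over $\st A$ which contains the bits in (ii), determines $X(n)$, and determines $a_\xi\res h$ for $\xi\in A_\star$.

For $\xi\in A_\star$, $x\in2^u$ and $\eps\in2$, choose a map $w_{\xi,x,\eps}$ from a $\beta$-cube to the assignments of the bits of $u^+\setminus u$ over $\xi$. We require that the values of $a_\xi\res h$ determined by $x\cup w_{\xi,x,\eps}(y)$ be $\eps$-good on $J_\xi$, and that they all take the value $\eps$ at $n$. This is possible by (iii) and Lemma~\ref{rich}(\ref{ramsey}), since a constant value at $n$ has to be $\eps$. Make the choice internally, and let it depend on $x$ only through the bits on which $a_\xi$ depends. We may use the same cube $H$, with $T$ factors, for all these maps.

Regard the disjoint union $S_2=F\sqcup(A\cap\Gamma)$ as a pullback of $A$, with hull $\bar u=u\sqcup A_i\sqcup A_\star$. For $x\in2^{\bar u}$ and $y\in H^{A_\star}$, define an assignment $z(x,y)$ of $u^+$ as follows:
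\begin{itemize}
\item on $u$ it agrees with $x$;
\item for $\xi\in A_i$, it gives $(\xi,n)$ the value $x(\xi)$;
\item for $\xi\in A_\star$, it extends $w_{\xi,\,x\res u,\,x(\xi)}(y_\xi)$;
\item on the remaining bits it is $0$.
\end{itemize}
Thus $z(x,y)$ determines $X(n)$, and it gives $a_\xi(n)=x(\xi)$ for all $\xi\in A_i\cup A_\star$.

Let $\bbQ'$ consist of the internal products $H'=\prod_{\xi\in A_\star}H'_\xi$, where $H'_\xi$ is a product of nonempty subsets of the factors of $H$, and $H'_\xi$ contains a $\gamma$-subcube for all standard $\xi$ and $\gamma$. Under inclusion this is a $\Pi$-order. For $c\in2$, let $Z_c(H')$ be the set of $x$ such that $z(x,y)$ gives $X(n)=c$ for all $y\in H'$. These sets satisfy the hypothesis of Theorem~\ref{HL}. Indeed, given $x$ and $H'$, saturation provides an infinite integer $\gamma$ and a hull of $A\cap\Lambda_\star$ of size at most $\gamma$ on which each $H'_\xi$ contains a $\gamma$-subcube. Shrink the other $H'_\xi$ to points and apply Lemma~\ref{rich}(\ref{ramsey}).

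We obtain $H'\in\bbQ'$, a target $(c,s,e)$ with $\dom s\subseteq F$, and a grid $\sigma:2^{u'}\to2^{\bar u}$ with $\sigma[s\cup e]\subseteq Z_c(H')$.

Now we define $r\leq q_t$. Identify each $\xi\in A_i$ with the bit $(\xi,n)$, and each $\xi\in A_\star$ with a new bit over $\xi$. Let $x\in2^{u'}$ denote the values of the bits in $u'$. For $\xi\in A_\star$, let $y_\xi$ be a function onto $H'_\xi$ of hyperfinitely many further new bits over $\xi$. Bind the bits of $u^+\setminus u'$ according to $z(\sigma(x),y)$. Only hyperfinitely many bits are involved, so $r$ is an internal condition. It hits $(c,s,e)$ at $n$. It leaves free the bits in $F$ and the bits $(\xi,n)$ for $\xi\in A\cap\Lambda_i$.

It also keeps each $(E,u_E)\in\Pi$. The points of $S_2$ over $E$, together with $u_E$, form a closed set $E'$. The part of $z(\sigma(x),y)$ over $\st E$ depends only on $\sigma(x)\res\st E'$ and on $y\res\st E$, and $\sigma(x)\res\st E'$ depends only on $x\res\st E'$.

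It remains to check richness. By (R), choose $h'\geq h$ such that for all $\xi\in A_\star$, all $\eps$, and every assignment $s'$ of the bits coding $x$ and $y$, the set $W^r_\xi(s')$ is $(\eps,\beta(T+1))$-rich on $[h',\infty)$. Let $\xi\in A\cap\Lambda_\star$, let $\gamma$ be standard, and let $s_0$ be a standard stem on $F$. Extend $s_0$ to some $x$ with $x(\xi)=\eps$, and let $y_\xi$ range over a $\gamma$-subcube of $H'_\xi$. By Lemma~\ref{rich}(\ref{concat}),
\[
W^r_\xi(s_0)\text{ is $(\eps,\gamma)$-rich on }J_\xi\cup[h',\infty).
\]
Next let $(\xi,s_1,\eps,\alpha,m)\in\Pi$, and let $l$ be standard. In $p$ and in $r$, $a_\xi\res l$ is the same function of finitely many bits in $F$. Take a standard witness that $W^p_\xi(s_1)$ is $(\eps,\alpha^+)$-rich on $[m,l)$. A second application of Lemma~\ref{rich}(\ref{concat}) shows that
\[
W^r_\xi(s_1)\text{ is $(\eps,\alpha^+)$-rich on }[m,l)\cup J_\xi\cup[h',\infty).
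\]
By saturation, this holds for one infinite $l\leq l'$ and all richness promises in $\Pi$.

Let $B=[l,l')\cup[h,h')$. This set is disjoint from all $B_{\xi,j}$, and it contains neither $n$ nor a standard integer. By transfer, Lemma~\ref{shift} applies to every finite complete subset of $\Pi$. By saturation we get $q'\leq q$ in $\bbQ$ with $q'_t=r$.
\end{proof}

By Claim~\ref{inner}, Theorem~\ref{HL} applies to $S_1$, $\bbQ$ and the countably many maps
\[
Z_{c,s,e}(q)=\{t\in2^v:q_t\text{ hits }(c,s,e)\text{ at }n\}.
\]
We obtain $q\in\bbQ$, a target $(c,s,e)$, a grid $\rho:2^{v'}\to2^v$, and a finite $t_0$ with $\rho[t_0]\subseteq Z_{c,s,e}(q)$. Form $q'\leq q$ by binding the bits of $v\setminus v'$ according to $\rho$ and those of $\dom t_0$ according to $t_0$. Then $q'$ hits the target at $n$. It keeps the freeness promises, and it leaves $(\xi,n)$ free for $\xi\in A\cap\Lambda_i$. It keeps the locality promises because $\rho$ is a grid.

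Finally, let $(\xi,s_1,\eps,\alpha,m)\in\Pi$. As $t$ ranges over $\rho[t_0]$, the restriction $j=t\res v_\xi$ takes infinitely many values, and for each of them $W^{q'}_\xi(s_1)\supseteq W^q_\xi(s_1\cup j)$. By Lemma~\ref{rich}(\ref{stagger}), $q'$ keeps the promise. So $n$ and $q'$ witness $(\dagger)$ in $\st V$ for all standard $\Pi_0$ and $k$, and the lemma follows by transfer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{canon}]
(1) Any condition has an extension $p$ that keeps $(\{\xi\},\emptyset)$ for all $\xi\in\dom e$. These reals $a_\xi$ then depend on disjoint sets of free bits. By (F) and (R), for every large $n\in Y^p_i$ some $p_s$ forces $n\in a^e$.

(2) Let $p^0$, $X$ and $A$ be as above. Say that a pair $(p,\Pi_0)$ \emph{misses} a target if $(\dagger)$ fails for some $k$. We first find a pair $(p,\Pi_0)$ with $p\leq p^0$, and a target $(c,s,e)$, such that $\Pi_0$ promises that $\dom s$ is free and no stronger pair misses the target.

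Suppose there are none. Play the fusion game on $A$ from $p^0$, against the strategy of Lemma~\ref{fusion}. By bookkeeping, Player I considers every target whose $s$ consists of relevant bits. If $s$ is still a stem, Player I promises that its bits are free and moves to a pair that misses the target. Apply Lemma~\ref{key} to the outcome $q$ and the set of all promises made. The resulting $s$ consists of relevant bits that were never bound, so some pair $(p_l,\Pi_l)$ of the play misses the resulting target. But $q\leq p_l$, and in particular $Y^q_i\subseteq^*Y^{p_l}_i$. So $(\dagger)$ for $(q,\Pi_l)$ and large $k$ gives a contradiction.

Now play the game again, starting from $(p,\Pi_0)$. No pair in this play misses $(c,s,e)$. So Player I can choose $n_k\geq k$ in $\bigcap_{l\leq k}Y^{p_l}_i$, play a condition $p_{k+1}$ that hits the target at $n_k$, and promise that $(\xi,n_k)$ is free for the first $k$ members of $A\cap\Lambda_i$. In the outcome $q$, replace $Y^q_i$ by $Y=\{n_k:k<\omega\}$. The result is still a condition below all $p_k$, and $s$ is a stem for it. The condition $q_s$ forces that $Y\in\calU_i$ and that $\dot X$ has the constant value $c$ on $Y\cap a^e$.
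\end{proof}

\begin{cor}\label{include}
$\bbP$ forces $C\subseteq\spec$ and $\mathfrak c=\lambda$.
\end{cor}

\begin{proof}
Fix $i\in I$. In $V[G]$, list $\calU_i\cap V$ as $\langle Y_\xi:\xi\in\Gamma\rangle$, with every set repeated infinitely often. Put $b_\xi=a_\xi\cap Y_\xi$, and let $b^e$ be the Boolean combination given by $e$. Then $b^e$ and $a^e$ agree on $\bigcap_{\xi\in\dom e}Y_\xi$. So the $b_\xi$ form an independent family of size $\theta_i$.

Given $X$, take $Y\in\calU_i\cap V$ and $e$ such that $X$ is constant on $Y\cap a^e$. Choose $\eta\notin\dom e$ with $Y_\eta=Y\cap\bigcap_{\xi\in\dom e}Y_\xi$. Then $b^e\cap b_\eta\subseteq Y\cap a^e$, so the family is maximal. Thus $C\subseteq\spec$, and Theorem~\ref{preserve} gives $\mathfrak c=\lambda$.
\end{proof}

\section{Restricting the spectrum}\label{section.restrictions}

Suppose we are given $\chi\geq\aleph_1$ names for subsets of $\omega$. For each name, choose a maximal antichain of conditions that read it. For each of these readings, choose a closed set of size at most $\aleph_1$ containing a support of it. By the chain condition, the union of all these closed sets has size at most $\chi$. We call it an \emph{envelope} of the names.

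\begin{lem}\label{lower}
$\bbP$ forces $\fri\geq\min C$.
\end{lem}

\begin{proof}
Let $\aleph_1\leq\chi<\min C$, let $N$ be an envelope of $\chi$ names for infinite sets, and choose $\xi\in\Lambda_\star\setminus N$. It suffices to show that $a_\xi$ splits each of these sets $\dot X$.

Any condition has an extension $q$ below one of the chosen readings of $\dot X$. We may assume that $q$ keeps $(E,\emptyset)$ and $(\{\xi\},\emptyset)$, where $E\subseteq N$ is the closed set chosen for that reading. For arbitrarily large $n$, some stem over $E$ forces $n\in\dot X$. By (R), if $n$ is large enough, either value of $a_\xi(n)$ is forced by a stem over $\xi$. These stems have disjoint domains, so they can be combined.
\end{proof}

The next proof is an isomorphism of names argument, in the tradition of~\cite{Blass,ShSp}. Since $\bbP$ is not homogeneous enough to copy conditions exactly, we use the closed sets $E(\zeta,\tau,F)$ to transfer them in one direction.

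\begin{thm}\label{exclude}
If $\min C<\chi<\lambda$ and $\chi\notin C$, then $\bbP$ forces $\chi\notin\spec$.
\end{thm}

\begin{proof}
Let $\mu=\sup(C\cap\chi)$. If $\mu<\chi$, then $\cf(\mu)>\omega$, as otherwise admissibility would put $\mu^+$ into $C\cap\chi$. In this case let $\kappa=\mu^+$. If $\mu=\chi$, then $\chi$ is inaccessible, and we let $\kappa=\chi$. In both cases $\kappa\leq\chi$ is regular, $\nu^{\aleph_0}<\kappa$ for all $\nu<\kappa$, and every member of $C$ is below $\kappa$ or above $\chi$.

Suppose $p_0$ forces that $\langle\dot X_\alpha:\alpha<\chi\rangle$ enumerates an independent family without repetition. Write $\dot X^e$ for its Boolean combinations. We find $p^*\leq p_0$ and a set that $p^*$ forces to split all of them.

Take a countably closed model $M$ containing these objects, with $|M|<\kappa$ and $M\cap\kappa\in\kappa$. Fix $\alpha\in\kappa\setminus M$. Let $p\leq p_0$ read $\dot X_\alpha$ and keep $(M\cap\Lambda,\emptyset)$. Let $A$ be a support of the reading with $A\setminus M$ infinite. Enumerate $A\setminus M$ injectively as $\langle\xi_n:n<\omega\rangle$, and let $\tau\in\calT$ be the space induced on $\omega$. If $i\in M$ and $\theta_i<\kappa$, then $\Lambda_i\subseteq M$. So no $\xi_n$ has label $\star$, and if its label $i$ belongs to $M$, then $\theta_i>\chi$.

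Let $I_0$ be the countable set of $i\in I\setminus M$ such that $A$ meets $\Lambda_i$ or $Y^p_i\neq\omega$. For $i\in I_0$ choose distinct labels $i^*\in\{\lambda\}\times\omega_1$ with $A\cap\Lambda_{i^*}=\emptyset$ and $Y^p_{i^*}=\omega$. For the other labels $i$ of members of $A$, put $i^*=i$.

Let $N$ be the union of an envelope of the names $\dot X^e$ and a closed set of size at most $\aleph_1$ containing $A\cap M$. Choose $\zeta<\chi^+$ such that $E^*=E(\zeta,\tau,\omega)$ is disjoint from $N$. If $\xi_n$ has label $i$, put
\[
\xi^*_n=(i^*,\zeta,\tau,n).
\]
This is a coordinate, because $\theta_{i^*}>\chi$. Obtain $p^*\leq p_0$ from $p\res M$ by setting $Y^{p^*}_{i^*}=Y^p_i$ for $i\in I_0$. Obtain a function $X^*$ from the reading of $\dot X_\alpha$ by replacing each variable $(\xi_n,\gamma)$ with $(\xi_n^*,\gamma)$. We claim that $p^*$ forces $X^*(z_G)$ to split every $\dot X^e$.

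Otherwise, some $q\leq p^*$ forces that $X^*(z_G)$ has a constant value $c$ on $\dot X^e\setminus k$. We may assume that $q$ is below one of the chosen readings $X^e$ of $\dot X^e$. Let $E_0\subseteq N$ be a closed set containing $A\cap M$ and a support of this reading. We may also assume that $q$ keeps $(E_0,\emptyset)$ and $(E^*,\emptyset)$. Any counterexample to the following would be witnessed by a stem, so
\begin{equation}\label{const}
X^*(z)\text{ has constant value $c$ on }X^e(z)\setminus k,\text{ for every }z\in[q].
\end{equation}

We now reflect $\alpha$ and $p$ into $M$. There are $\alpha'<\kappa$, $p'\leq p_0$, coordinates $\xi'_n$, and labels $i'$ for $i\in I_0$, such that:
\begin{enumerate}[(a)]
\item The renaming $\xi_n\mapsto\xi'_n$, $i\mapsto i'$, extended by the identity on the other coordinates and labels involved in $A$ and $p$, is injective and respects labels. It carries $p$ to $p'$, and it carries the reading of $\dot X_\alpha$ to a reading $X'$ of $\dot X_{\alpha'}$.
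\item The enumeration $\langle\xi'_n:n<\omega\rangle$ induces $\tau$.
\item $\alpha'\notin\dom e$, no $\xi'_n$ is in the support of $q$, and $Y^q_{i'}=\omega$ for $i\in I_0$.
\end{enumerate}
Indeed, (c) asks us to avoid a countable set $Z$. Since $M$ is countably closed, it contains $Z\cap M$ and the countable description of $p$ and its reading up to the renaming. The original objects fit this description and avoid $Z\cap M$. So some objects in $M$ do the same, and these avoid $Z$.

Let $D$ be the countable set of bits over $E^*$ that are used by $q$, occur in $X^*$, or lie in some $\{\xi^*_n\}\times\omega$. Define an injection $\pi$ on $D$ as follows. If $(\xi'_n,\gamma)$ is free in $p'$, let $\pi(\xi^*_n,\gamma)=(\xi'_n,\gamma)$. Send every other bit over $E(\zeta,\tau,\{n\})$ to a new bit over $\xi'_n$. Let $r$ have:
\begin{itemize}
\item the equations of $q$;
\item the $\pi$-images of the equations of $q$ for bits over $E^*$;
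\item the equations of $p'$ for bits over the $\xi'_n$, after substituting for the variables bound by the first two groups.
\end{itemize}
Put $Y^r_{i'}=Y^q_{i^*}$ for $i\in I_0$, and use the sets of $q$ at all other labels.

We check that $r$ is a condition. Let $E$ be closed. By (b), the set $F=\{n:\xi'_n\in E\}$ is closed in $\tau$. So (L) for $q$ and $E(\zeta,\tau,F)$ gives (L) for the second group of equations. Clause (L) for the third group then follows by substitution.

For (F), suppose $\xi_n$ has label $i$. The set that $r$ attaches to the label of $\xi'_n$ is $Y^q_{i^*}\subseteq^*Y^p_i$. For almost all $m$ in this set, $(\xi'_n,m)$ is free in $p'$ and $(\xi^*_n,m)$ is free in $q$, so $(\xi'_n,m)$ is free in $r$. At the other coordinates (F) is inherited from $q$. So is (R), as no $\xi'_n$ has label $\star$.

Clearly $r\leq q$. Since $q\leq p\res M$, we also have $r\leq p'$. Given $z\in[r]$, give each $q$-free bit $b\in D$ the value $z(\pi(b))$, keep the values of the other $q$-free bits, and extend to a solution $\tilde z\in[q]$. Then $\tilde z(b)=z(\pi(b))$ for all $b\in D$, and $\tilde z$ agrees with $z$ over $E_0$. Hence $X^*(\tilde z)=X'(z)$ and $X^e(\tilde z)=X^e(z)$. By \eqref{const}, $r$ forces that $\dot X_{\alpha'}$ is constant on $\dot X^e\setminus k$. As $\alpha'\notin\dom e$, this contradicts independence.
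\end{proof}

Combining Theorem~\ref{preserve}, Corollary~\ref{include}, Lemma~\ref{lower} and Theorem~\ref{exclude}, we obtain:

\begin{thm}\label{main}
Assume $\mathrm{GCH}$. Let $C$ be admissible, and suppose that $\max C$ carries a cofinal Kurepa family. Then there is a proper $\aleph_2$-c.c.\ poset forcing $\spec=C$.
\end{thm}

\begin{cor}
Assume $V=L$.
\begin{enumerate}
\item For every uncountable cardinal $\theta$, there is a cofinality-preserving extension with $\spec=\{\theta,\theta^+\}$, and hence with $\fri=\theta$.
\item Let $S$ be any set of uncountable cardinals, and let $\lambda>\sup S$ have uncountable cofinality. There is a cofinality-preserving extension with $\mathfrak c=\lambda$ and $S\subseteq\spec$, in which every other member of $\spec$ below $\lambda$ is either a singular limit point of $S$, or the successor of a member or limit point of $S$ of countable cofinality.
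\end{enumerate}
\end{cor}

\begin{proof}
The set $\{\theta,\theta^+\}$ is admissible. So is the set obtained by adding to $S\cup\{\lambda\}$ the cardinals described in (2).
\end{proof}

\section{Questions}\label{section.questions}

\begin{enumerate}
\item Is $\spec$ closed under singular limits? In particular, can it contain every $\aleph_n$ with $n\geq1$ and omit $\aleph_\omega$?
\item Is it consistent that $\aleph_\omega\in\spec$ and $\aleph_{\omega+1}\notin\spec$?
\item Does Theorem~\ref{main} hold without the cofinal Kurepa family?
\item Is there an analogous theorem for the spectrum of maximal $\sigma$-independent families studied in~\cite{EF}?
\end{enumerate}

\end{document}
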